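\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator*{\Res}{Res}

\def\BC{{\mathbb C}}
\def\BR{{\mathbb R}}
\def\BQ{{\mathbb Q}}
\def\BZ{{\mathbb Z}}
\def\BD{{\mathbb D}}
\def\BH{{\mathbb H}}
\def\BA{{\mathbb A}}
\def\Qbar{\overline{\mathbb Q}}
\def\CO{{\mathcal O}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\N{{\mathcal N}}
\def\Y{{\mathcal Y}}
\def\e{{\mathbf e}}
\def\reg{{\mathrm r}}

\begin{document}

\title[Hodge-$\D$ over number fields]
{The Hodge-$\D$-conjecture for $K3$ and Abelian Surfaces over Number Fields}
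\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14C25, 14C30, 14J28, 19F27}
\keywords{$K3$ surface, regulator, higher Chow group, Green function, theta series}

\begin{abstract}
Let $X$ be a $K3$ or Abelian surface over a number field $K$. We prove that
the regulator $\CH^2(X,1)\otimes\BR\to H^3_{\D}(X_{/\BR},\BR(2))$ is
surjective if $X$ has no complex multiplication, its conjugates are pairwise
non-isogenous, and its Galois representation satisfies a parity condition.
The cycles are defined over $K$, and all archimedean places are treated at
once. The hypotheses hold for every $K3$ surface over $\BQ$ of geometric
Picard number one and degree greater than two, and for every Jacobian over
$\BQ$ of geometric Picard number one of a curve $y^2=f(x)$ with $\deg f=5$.
We also show that in the theorem of Chen and Lewis on general complex $K3$
surfaces, cycles over an arbitrary field of definition suffice exactly when
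the degree is greater than two.
\end{abstract}

\maketitle

\section{Statement of results}\label{SEC1}

Let $X$ be a smooth projective surface over a number field $K$, and let
$X_\sigma$ be the complex surface attached to an embedding
$\sigma:K\to\BC$. Beilinson's regulator is a map
\[
\reg:\CH^2(X,1)\to H^3_{\D}(X_{/\BR},\BR(2))
=\Big(\bigoplus_\sigma H^{1,1}(X_\sigma,\BR(1))\Big)^{F_\infty},
\]
where $F_\infty$ is complex conjugation. The Hodge-$\D$-conjecture
\cite{Bei,Ja} predicts that $\reg\otimes\BR$ is surjective.

The analogous assertion for complex surfaces is false \cite{MS}. Chen and
Lewis \cite[Theorem 1.1]{C-L} proved that it does hold for general $K3$
surfaces, general Abelian surfaces and general products of two elliptic
curves, where ``general'' excludes a real analytic subset of moduli. Their
degeneration argument does not identify this subset. It treats one embedding
at a time, and its cycles live over an unspecified extension of the ground
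field. As they point out, the conjecture over number fields remains open.
Enlarging $K$ does not make it easier, since by taking norms the conjecture
for a finite extension of $K$ implies the conjecture for $K$.

Put $\overline X=X\times_K\Qbar$. Call a $\Gal(\Qbar/K)$-module
\emph{asymmetric} if it has an element that is not conjugate to its negative.
Our main result is the following (see Sec.~\ref{SEC2} for the other terms).

\begin{thm}\label{THM1}
Let $X$ be a $K3$ or Abelian surface over a number field $K$. Assume that

\medskip

{\rm (a)} the surfaces $X_\sigma$ have no complex multiplication;

\medskip

{\rm (b)} $X_\sigma$ and $X_{\sigma'}$ are not isogenous for
$\sigma\ne\sigma'$;

\medskip

{\rm (c)} one of the following holds:
\begin{itemize}
\item[{\rm (c1)}] $X$ is a $K3$ surface, and the discriminant group of
$\NS(\overline X)$ is asymmetric;
\item[{\rm (c2)}] $\overline X$ is an Abelian surface or a $K3$ surface with
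a genus one fibration, and the Brauer group $\Br(\overline X)$ is asymmetric.
\end{itemize}

\medskip

\noindent Then
$\reg\otimes\BR:\CH^2(X,1)\otimes\BR\to H^3_{\D}(X_{/\BR},\BR(2))$ is
surjective.
\end{thm}

Condition (a) is automatic when the Picard number is odd, and (b) is empty
when $K=\BQ$. Any invariant element of order greater than two makes a module
asymmetric. Thus the theorem applies to whole classes of surfaces.

\begin{cor}\label{COR1}
The Hodge-$\D$-conjecture holds for

\medskip

{\rm (i)} every $K3$ surface over $\BQ$ of geometric Picard number one and
degree greater than two;

\medskip

{\rm (ii)} every Abelian surface over $\BQ$ of geometric Picard number one
which has no principal polarization over $\Qbar$, or which is the Jacobian of
a curve $y^2=f(x)$ with $f$ of degree $5$;

\medskip

{\rm (iii)} $E\times E$, where $E$ is an elliptic curve without complex
multiplication over a number field containing an imaginary quadratic field,
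and the curves $E_\sigma$ are pairwise non-isogenous.

\medskip

\noindent In {\rm (i)} and {\rm (ii)} one may replace $\BQ$ by any number
field, provided that {\rm (b)} holds.
\end{cor}

For instance, by \cite{Za2}, (ii) applies to $y^2=x^5-x-1$. The same method
sharpens the theorem of Chen and Lewis over $\BC$.

\begin{thm}\label{THM2}
{\rm (i)} Let $X$ be a polarized $K3$ surface of degree $2d\ge4$ over a field
$k\subset\BC$. If $X_\BC$ is general, then the regulators of the classes in
$\CH^2(X,1)$, defined over $k$, span $H^{1,1}(X_\BC,\BR(1))$.

\medskip

{\rm (ii)} Every complex $K3$ surface of degree two and Picard number one has
a model over a subfield of $\BC$ for which these regulators span only the
line of the polarization.
\end{thm}

We have not been able to remove (a)--(c). Theorem~\ref{THM2}(ii) shows that a
parity condition is unavoidable for a construction that works uniformly in
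families, as ours does. We make no claim about integrality of the cycles or
about $L$-values.

Over number fields, the classical cases of the conjecture come from modular
units, beginning with Beilinson's theorem on products of modular curves
\cite{Bei}. Closest to Corollary~\ref{COR1}(ii) is the work of A'Campo, Bekki
and Horawa \cite{ABH}. They construct integral classes on squares of genus
two curves over $\BQ$, and certify numerically for 41 curves that the
regulator determinant is nonzero. Regulators in families were related to
higher Green functions by Mellit \cite{Me} and in \cite{CDKL}. Sreekantan
\cite{Sr1,Sr2} constructed cycles with boundary on Noether--Lefschetz
divisors and proposed that their regulators are Borcherds lifts.
Proposition~\ref{PROPREG} is a statement of that kind.

Several of our tools are borrowed. The relations in Sec.~\ref{SEC4} come from
the Quot scheme localization of Marian, Oprea and Pandharipande \cite{MOP},
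pushed to the universal surface in the spirit of \cite{P-Y}. The Green
functions of Sec.~\ref{SEC5} adapt a construction of Ehlen and Sankaran
\cite{E-S} to the local coefficients of Funke and Millson \cite{F-M}. In
Sec.~\ref{SEC6}, heights control the distance to special divisors as in the
work of Charles \cite{Ch}, and Ratner's theorem is applied to theta series as
in the work of Marklof \cite{Mk}.

\section{Notation}\label{SEC2}

For a complex $K3$ or Abelian surface $Y$, we regard $H(Y)=H^2(Y,\BQ(1))$ as
a Hodge structure of weight zero. We write $(\ ,\ )$ for the \emph{negative}
of the intersection form and put $Q(\lambda)=(\lambda,\lambda)/2$. Ordinary
intersection numbers are written $a\cdot b$. Let $T(Y)\subset H(Y)$ be the
orthogonal complement of $\NS(Y)$.

The Hodge endomorphisms of $T(Y)$ form a totally real field or a CM field
\cite{Za1}. In the first case we say that $Y$ has \emph{no complex
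multiplication}. All Hodge endomorphisms are then self-adjoint, so the Hodge
isometries of $T(Y)$ are $\pm1$. Two surfaces are \emph{isogenous} if there
is a Hodge isometry between their spaces $T$. An isometry is
\emph{anti-Hodge} if it interchanges the types $(1,-1)$ and $(-1,1)$.
``General'' means outside a proper real analytic subset of a nonempty Zariski
open subset of moduli.

A class in $\CH^2(Y,1)$ is a sum $\sum(f_j,C_j)$ of rational functions on
curves with $\sum\mathrm{div}(f_j)=0$. Up to a universal constant, its
regulator is the functional $\omega\mapsto\sum\int_{C_j}\omega\log|f_j|$. The
regulator commutes with correspondences, and takes a norm to the sum over
conjugates.

For $X$ over $K$, conjugation of points and coefficients gives an anti-Hodge
isometry $F_\infty:H(X_\sigma)\to H(X_{\bar\sigma})$. Let $T_f$ be the
transcendental part of $H^2_{\text{\'et}}(\overline X,\BA_f(1))$. An
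embedding $\iota:\Qbar\to\BC$ extending $\sigma$ identifies $T_f$ with
$T(X_\sigma)\otimes\BA_f$, and the identifications for $\iota$ and
$\bar\iota$ differ by $F_\infty$. The group $\Br(\overline X)$ is the
quotient of $T_f$ by a compact open subgroup. Since Galois orbits are
compact, rescaling shows that $\Br(\overline X)$ is asymmetric if and only if
$T_f$ is.

Finally, $\e(z)=e^{2\pi iz}$. For $\tau$ in the upper half plane $\BH$ we put
$v=\mathrm{Im}\,\tau$ and $q=\e(\tau)$.

\section{Basic strategy over a number field}\label{SEC3}

Fix $d\ge1$. Let $\Lambda$ be the $K3$ lattice, of signature $(19,3)$ in our
convention, and let $H\in\Lambda$ be primitive with $Q(H)=-d$. Put
$L=H^\perp$ and $V=L\otimes\BQ$, and fix a norm $|\ |$ on $V_\BR$. The cosets
of $L$ in $L^\vee$ are the sets
\[
\gamma_t=\{\lambda\in V:\lambda+tH\in\Lambda\},\qquad t\in\tfrac1{2d}\BZ .
\]
Let $\BD$ be a component of the space of isotropic lines
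$\BC\Omega\subset V_\BC$ with $(\Omega,\overline\Omega)<0$. Let $\Gamma_L$ be
the group of isometries of $L$ preserving $\BD$ and every $\gamma_t$.

A point $x=\BC\Omega$ of $\BD$ gives an orthogonal splitting
$V_\BR=V_+\oplus V_-$, where $V_-$ is the negative plane spanned by
$\mathrm{Re}\,\Omega$ and $\mathrm{Im}\,\Omega$. We write
\[
\lambda=\lambda_++\lambda_-,\qquad R(\lambda)=-Q(\lambda_-)\ge0 .
\]
For $Q(\lambda)>0$, the equation $R(\lambda)=0$ defines a divisor
$\BD_\lambda\subset\BD$. The transcendental space $T_x$ is the smallest
subspace of $V$ whose real span contains $V_-$. Put
$T_x^+=(T_x\otimes\BR)\cap V_+$.

Let $\F$ be the moduli stack over $\BQ$ of primitively polarized $K3$
surfaces of degree $2d$. Then $\F(\BC)$ is the quotient by $\Gamma_L$ of the
complement in $\BD$ of the divisors $\BD_\lambda$ for the \emph{roots}
$\lambda\in L$, $Q(\lambda)=1$. A full level $3$ structure gives a finite
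\'etale Galois cover $S\to\F$ by a smooth quasi-projective scheme \cite{Ri},
with universal surface $\pi:\Y\to S$. An object over $S$ is called
\emph{invariant} if it is invariant under the deck group. The polarization is
a $\BQ$-divisor class $H$ on $\Y$. Put
\[
\C=\CH^2(\Y)_\BQ\big/\big(\pi^*\CH^2(S)_\BQ+H\cdot\pi^*\CH^1(S)_\BQ\big).
\]

For $m>0$ and $\gamma=\gamma_t$, consider the components of $\Pic(\Y/S)$ that
parametrize classes $a=tH+\lambda$ with $Q(\lambda)=m$. They are smooth of
dimension $18$, and finite and unramified over $S$. Pushing forward the
$\BQ$-divisor class $a-tH$ from the surfaces over them gives an invariant
class
\[
z(m,\gamma)\in\C .
\]
On $\BD$ it is the locally finite sum of the pairs $(\BD_\lambda,\lambda)$
with $\lambda\in\gamma$ and $Q(\lambda)=m$.

The proof has three parts. In Sec.~\ref{SEC4} we show that these classes span
a finite dimensional space. Each relation among them is the boundary of a
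higher Chow cycle, and in Sec.~\ref{SEC5} we identify its regulator with a
combination of Green functions. In Sec.~\ref{SEC6} we determine when all the
Green functions can satisfy one linear relation at finitely many points. A
failure of Theorem~\ref{THM1} will produce such a relation at the period
points of surfaces isogenous to the $X_\sigma$.

\section{Noether--Lefschetz cycles on the universal $K3$ surface}\label{SEC4}

\begin{prop}\label{PROPFIN}
The classes $z(m,\gamma)$ span a finite dimensional subspace of $\C$.
\end{prop}

\subsection{Cycles over a Noether--Lefschetz divisor}

Let $Z\subset\F_\BC$ be an irreducible Noether--Lefschetz divisor. The Hodge
classes in $L^\vee$ at its geometric generic point are the multiples of a
primitive vector $\lambda_Z$. Put $m(Z)=Q(\lambda_Z)$. By Eichler's criterion
\cite[Prop.~3.3]{GHS}, the $\Gamma_L$-orbit of a primitive vector of $L^\vee$
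is determined by its norm and its class modulo $L$. In particular $Z$ is
defined over $\BQ$. Let $z_Z$ be the part of $z(m(Z),\lambda_Z+L)$ that comes
from primitive vectors. It vanishes if $2\lambda_Z\in L$.

The class in $\C$ of a cycle lying over $Z$ depends only on the divisor
classes, modulo $H$, which it cuts on the geometric generic fibers. So an
invariant cycle over $Z$ is a multiple of $z_Z$, and it suffices to bound the
span of the $z_Z$.

If $tH+\lambda$, with $\lambda\ne0$, is effective on the geometric generic
fiber over $Z$, then
\begin{equation}\label{EEFF}
m(Z)\le dt^2+1 .
\end{equation}
Indeed, some irreducible component has class $t'H+\lambda'$ with
$\lambda'\ne0$ and $0<t'\le t$, and its self-intersection
$2dt'^2-2Q(\lambda')$ is at least $-2$.

\subsection{Relations from a Quot scheme}

Let $n$ be large and such that $nH$ is a line bundle, and let $c>0$. Let
$M\to S$ be the relative Quot scheme of sequences
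\[
0\to E\to\CO^{\oplus2}\to F\to0,\qquad
\mathrm{rk}\,E=2,\quad c_1(E)=-nH,\quad c_2(E)=c,
\]
on the fibers of $\pi$. Since $F$ is torsion, $\Ext^2(E,F)=0$. The natural
map $\Ext^1(E,F)\to H^2(\CO)$ is onto, being dual to the extension class.
Thus the determinant map from the derived Quot scheme to the derived relative
Picard scheme $\mathbf{Pic}$ is quasi-smooth. Its fiber over the section $nH$
gives $M$ a reduced virtual class $[M]^{\rm red}$ of relative dimension
$2c+1$. See \cite[Lemmas 1 and 2]{MOP}, and \cite{STV} for the derived
determinant.

Let $\mathbb G_m$ scale the second summand of $\CO^{\oplus2}$, with
equivariant parameter $u$. Let $p_1,p_2$ be the projections of $M\times_S\Y$,
and let $\Delta=c_1(E)^2-4c_2(E)$ be the equivariant discriminant of the
universal kernel. For $j$ odd and $l\ge0$, put $k=j+2l$ and consider
\begin{equation}\label{EPUSH}
p_{2*}\Big(\Delta\cdot p_1^*\big((p_{1*}\Delta H)^j\,(p_{1*}\Delta H^2)^l
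\cap[M]^{\rm red}\big)\Big)\ \in\ \CH^*(\Y)_\BQ[u].
\end{equation}
Its part in $\CH^2(\Y)$ is the coefficient of $u^{k-1-2c}$, and so vanishes
for $k\le2c$. By virtual localization \cite{G-P}, the corresponding
contributions of the fixed loci then add up to zero in $\C$. We average this
relation over the deck group.

At a fixed point, $F=F_1\oplus F_2$ and
$E=E_1\oplus E_2=I_1(-a)\oplus I_2(-b)$. Here $a$ and $b$ are effective
divisors with $a+b=nH$, and $I_1,I_2$ are ideal sheaves of total colength
$c-a\cdot b$. Write $a=tH+\lambda$. There are three kinds of fixed loci.

\medskip

(I) \emph{$F_1=0$ or $F_2=0$.} The locus is $\Y^{[c]}\times_S|nH|$, and its
obstruction bundle and virtual normal bundle are tautological
\cite[\S1.2]{MOP}. The recursion of \cite[\S\S1--3]{EGL} consists of Chow
group identities on nested Hilbert schemes, and applies to a smooth
projective family. It expresses the contribution as a universal polynomial in
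$H$, $c_1(T_\pi)$, $c_2(T_\pi)$ and classes from $S$. Since $c_1(T_\pi)$
comes from $S$, the contribution lies in the span of $H^2$ and $c_2(T_\pi)$
in $\C$.

\medskip

If $F_1,F_2\ne0$, the derived fixed locus is the fiber product over
$\mathbf{Pic}$ of two derived Quot schemes of $\CO$, mapped by $a$ and
$nH-b$. Both are quasi-smooth over $\mathbf{Pic}$, as above. So its virtual
class is the virtual pullback \cite{Man} of that of a component of
$\mathbf{Pic}$.

\medskip

(II) \emph{$F_1,F_2\ne0$ and $\lambda=0$.} The component of $\mathbf{Pic}$
has virtual class $c_1(R^2\pi_*\CO)\cap[S]$. The contribution is therefore a
product of a divisor class on $S$ with one on $\Y$, and is zero in $\C$.

\medskip

(III) \emph{$\lambda\ne0$.} The component of $\mathbf{Pic}$ is smooth of the
expected dimension and lies over some $Z$. The contribution is a multiple of
$z_Z$, which can be computed on the geometric generic fiber.

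\medskip

We need the multiple in (III) when $a\cdot b=c$, so that $I_1=I_2=\CO$. Put
$A=\chi(a)$, $B=\chi(b)$ and $C=\chi(a-b)$. By Riemann--Roch,
\[
A=2+dt^2-Q(\lambda),\qquad A+B=4+dn^2-c,\qquad C=2+dn^2-2c .
\]

\begin{lem}\label{LEMRES}
Assume $a\cdot b=c$ and $A,B\ge1$, and that $2r=2C+1+k$ satisfies
$0\le2r\le A+B-2$. Modulo $H$, each of the loci $(a,b)$ and $(b,a)$
contributes on the generic fiber the divisor class
\[
(4d)^j(2d)^l(2t-n)^j\,N\lambda,
\]
where $N\ne0$ depends only on $A$, $B$, $C$ and $r$.
\end{lem}

\begin{proof}
The fiber is $|a|\times|b|$, with hyperplane classes $h_1,h_2$. The
obstruction bundles are $H^1(a)\otimes\CO(h_1)$ and $H^1(b)\otimes\CO(h_2)$,
so the virtual class is $\mathbb P^{A-1}\times\mathbb P^{B-1}$. Put
$w=u+h_1-h_2$. The normal complex $\RHom(E_1,F_2)\oplus\RHom(E_2,F_1)$ has
Euler class
\[
(-1)^C(u+h_1)^A(h_2-u)^Bw^{-2C}.
\]
We have $\Delta=(a-b+w)^2$, so that
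\[
p_{1*}\Delta H=4d(2t-n)w,\qquad p_{1*}\Delta H^2=2dw^2 .
\]
The part of $\Delta$ that is a divisor on the surface is $4w\lambda$ modulo
$H$. Setting $u=2$, $x=1+h_1$ and $y=1-h_2$, we obtain the stated formula,
with $N$ equal to $(-1)^{C+1}$ times a power of $2$ times
\[
I=\Res_{x=1}\Res_{y=1}\frac{(x+y)^{2r}\,dx\,dy}{(x^2-1)^A(y^2-1)^B}.
\]
Interchanging $a$ and $b$ preserves $N$, and changes the signs of both
$\lambda$ and $(2t-n)^j$.

Now $\Res_{x=1}x^i(x^2-1)^{-A}dx=\frac12\binom{(i-1)/2}{A-1}$, which is zero
for odd $i<2A-1$. So only even powers of $x$ and $y$ contribute to $I$. Using
$\Gamma(i+\frac12)=(2i)!\sqrt\pi/(4^ii!)$ and Vandermonde's identity, we get
\begin{align*}
I&=\frac{\pi\,(2r)!}{4^{r+1}\Gamma(A)\Gamma(B)}\sum_{i=0}^r
\frac1{i!\,(r-i)!\,\Gamma(i+\frac32-A)\,\Gamma(r-i+\frac32-B)}\\
&=\frac{\pi\,(2r)!}
{4^{r+1}\Gamma(A)\Gamma(B)\Gamma(r+\frac32-A)\Gamma(r+\frac32-B)}
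\binom{2r+1-A-B}{r}.
\end{align*}
This is nonzero because $2r+1-A-B<0$.
\end{proof}

\subsection{Proof of Proposition \ref{PROPFIN}}

Let $W_n\subset\C$ be the finite dimensional space spanned by $H^2$,
$c_2(T_\pi)$ and the $z_Z$ with $m(Z)\le\frac4{25}dn^2+1$. For $n$ large we
prove, by induction on $c\le dn^2$:

\medskip

$(*)$ \emph{If $nH=a+b$ on the geometric generic fiber over $Z$, with $a,b$
effective, $a\notin\BQ H$ and $a\cdot b\le c$, then $z_Z\in W_n$.}

\medskip

\noindent Since $a\cdot b=2dt(n-t)+2Q(\lambda)>0$, there is nothing to prove
for $c\le0$.

Consider a decomposition with $a\cdot b=c$, ordered so that $t\le n/2$. If
$t\le2n/5$, then $z_Z\in W_n$ by \eqref{EEFF}. If $\lambda$ is not primitive
in $L^\vee$, then $m(Z)\le Q(\lambda)/4\le dn^2/8$, and again $z_Z\in W_n$.
If $\lambda$ is primitive and $t=n/2$, then $2\lambda\in L$ and $z_Z=0$.

In the remaining cases $\lambda$ is primitive and $2n/5<t<n/2$. Here $t$
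determines $Q(\lambda)$ and $\lambda+L$, and hence determines $Z=Z_t$. There
are at most $dn$ such values of $t$. If there is one at all, then
$c\ge\frac{12}{25}dn^2$. Moreover $B\ge A\ge1$ by \eqref{EEFF}.

Let $k$ be the largest odd integer with $k\le3c-dn^2-3$. Then
$2dn\le k\le2c$ for $n$ large, and $2C+1+k$ is $A+B-2$ or $A+B-3$. Since
$A+B\ge4$, Lemma~\ref{LEMRES} applies. In the relation given by
\eqref{EPUSH}, the loci with $a\cdot b<c$ contribute elements of $W_n$ by
induction. So do the loci (I) and (II) and the cases already treated. Hence
\[
\sum_t(2t-n)^jN_t\,z_{Z_t}\in W_n\qquad(j=1,3,\dots,k),
\]
with all $N_t\ne0$. The numbers $(2t-n)^2$ are distinct and nonzero, so every
$z_{Z_t}$ lies in $W_n$. This proves $(*)$.

Now let $m(Z)\le dn^2/5$. Choose $t$ with $n/2-1<t\le n/2$ such that
$a=tH+\lambda_Z$ is integral. For $n$ large, $a$ and $b=nH-a$ have positive
square and positive degree, so they are effective. Also
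$a\cdot b\le\frac9{10}dn^2$. Thus $z_Z\in W_n$. Since $\frac15>\frac4{25}$
and $n$ ranges over an arithmetic progression, the spaces $W_n$ stabilize.
\qed

\section{A regulator formula}\label{SEC5}

\subsection{Green functions}

Let $p$ be a homogeneous polynomial of degree $k$ on $V_+$, and let
$\Delta_+$ be the Laplacian of $V_+$. By \cite[Theorem 4.1]{Bo}, the vector
with components
\begin{equation}\label{ETHETA}
v\sum_{\lambda\in\gamma}\big(e^{-\Delta_+/8\pi v}p\big)(\lambda_+)\,
e^{-4\pi vR(\lambda)}q^{Q(\lambda)},\qquad\gamma\in L^\vee/L,
\end{equation}
transforms with weight $\frac{17}2+k$ under the Weil representation of
$\mathrm{Mp}_2(\BZ)$ on $\BC[L^\vee/L]$. All modular forms below belong to
this unitary representation. Put $\kappa=23/2$ and
\[
\Theta_\gamma(\tau,x)=\sum_{\lambda\in\gamma}
\lambda_+\,e^{-4\pi vR(\lambda)}q^{Q(\lambda)}.
\]
Then $v\Theta$ has weight $\kappa-2$ and decays exponentially at the cusp. So
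$v^{\kappa/2}\Theta$ and its derivatives in $x$ are bounded on $\BH$, locally
uniformly in $x$. With $dA$ the Lebesgue measure, define
\[
\Psi(\tau,x)=\frac1{2\pi i}\int_\BH\frac{\Theta(\tau',x)}{v'}
\Big(\frac{\tau'-\bar\tau'}{\tau-\bar\tau'}\Big)^{\kappa-1}
\frac{dA(\tau')}{\tau-\tau'} .
\]
This Cauchy kernel is equivariant under $\mathrm{Mp}_2(\BR)$, and the
integral converges because $\kappa>2$. Hence $\Psi$ is smooth, has weight
$\kappa$, and satisfies the same bounds as $\Theta$. Moreover
$\partial\Psi/\partial\bar\tau=\Theta/2iv$.

Write $\Psi_\gamma=\sum_m\Psi_{m,\gamma}(v,x)q^m$. With
$E_1(s)=\int_1^\infty e^{-st}dt/t$, put
\begin{equation}\label{EGREEN}
\Phi_{m,\gamma}(x)=
\sum_{0\ne\lambda\in\gamma,\ Q(\lambda)=m}\lambda_+\,E_1(4\pi vR(\lambda))
-\Psi_{m,\gamma}(v,x).
\end{equation}
The equation for $\partial\Psi/\partial\bar\tau$ says that this does not
depend on $v$. Letting $v\to\infty$ gives $\Phi_{m,\gamma}=0$ for $m\le0$.
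For $m>0$ it is a $\Gamma_L$-invariant section of the bundle $V_+$, locally
equal to a finite sum $-\sum\lambda_+\log R(\lambda)$ plus a smooth section.

For $\omega\in T_x^+$ we define $(\Phi_{m,\gamma}(x),\omega)$ at every $x$ by
omitting from \eqref{EGREEN} the terms with $R(\lambda)=0$. These $\lambda$
are orthogonal to $T_x$, so the result is still independent of $v$.

For a finitely supported real family $c=(c_{m,\gamma})_{m>0}$, put
$\Phi_c=\sum c_{m,\gamma}\Phi_{m,\gamma}$. Let $\N$ be the space of those $c$
for which
\[
\sum c_{m,\gamma}\,z(m,\gamma)=0\ \text{ in }\C\otimes\BR,\qquad
\sum c_{m,\gamma}\,b_{m,\gamma}=0
\]
for the coefficients $b_{m,\gamma}$ of every cusp form of weight $\kappa$. By
Proposition~\ref{PROPFIN}, \emph{$\N$ has finite codimension}.

\subsection{A differential equation}

Grade the $V_\BC$-valued forms on $\BD$ by the sum of the type of the form
and the Hodge type of its value. The flat connection splits as
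$\nabla=D'+D''$, where $D'$ has bidegree $(1,0)$ and $D''$ has bidegree
$(0,1)$. These two operators are conjugate, have square zero, and
anticommute.

\begin{lem}\label{LEMPDE}
If $c\in\N$, then $D'D''\Phi_c=0$ away from the singularities of $\Phi_c$.
\end{lem}

\begin{proof}
Take a frame $\Omega$ with $(\Omega,\overline\Omega)=-1$ and an orthonormal
frame $(e_j)$ of $V_+$, both with vanishing connection form at a given point.
There
\[
\nabla\Omega=\theta:=\sum\theta_je_j,\qquad
\nabla e_j=\theta_j\overline\Omega+\bar\theta_j\Omega,
\]
with $(1,0)$-forms $\theta_j$. Write
$\lambda=\sum y_je_j+s\overline\Omega+\bar s\Omega$, and put
$\zeta=\sum y_j\theta_j$ and $\eta=\sum\theta_j\wedge\bar\theta_j$. Then
$R=|s|^2$, $ds=-\zeta$, $\partial\bar\partial\log R=\eta$, and
\[
D'\lambda_+=-\bar s\theta+\bar\zeta\Omega,\qquad
D''\lambda_+=-s\bar\theta+\zeta\overline\Omega .
\]
Flatness of $\lambda$ gives $D''\lambda_+=-D'(s\overline\Omega)$, so
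$D'D''\lambda_+=0$. For $g=E_1(4\pi vR)$ we find
\[
\partial g=e^{-4\pi vR}\,\zeta/s,\qquad
\partial\bar\partial g=e^{-4\pi vR}(4\pi v\,\zeta\wedge\bar\zeta-\eta).
\]
The Leibniz rule now gives
\begin{align*}
D'D''(g\lambda_+)&=e^{-4\pi vR}\big(4\pi v\,\zeta\wedge\bar\zeta\,\lambda_+
-\eta\,\lambda_+-\theta\wedge\bar\zeta-\zeta\wedge\bar\theta\big)\\
&=4\pi v\,e^{-4\pi vR}\big(e^{-\Delta_+/8\pi v}p\big)(\lambda_+),
\end{align*}
where $p(\lambda_+)=\zeta\wedge\bar\zeta\,\lambda_+$ is cubic in the $y_j$.

So $\sum_m(D'D''\Phi_{m,\gamma})q^m$ is $4\pi$ times a series \eqref{ETHETA}
with $k=3$, minus $D'D''\Psi_\gamma$. It has weight $\kappa$, is holomorphic
in $\tau$, and is $O(v^{-\kappa/2})$. It is therefore a cusp form, and $c$
annihilates its coefficients.
\end{proof}

\subsection{Construction of the cycles}

\begin{prop}\label{PROPREG}
For $c\in\N$ there are a dense invariant open subset $U\subset S$ and an
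invariant class $\xi_c\in\CH^2(\Y_U,1)\otimes\BR$, both defined over $\BQ$,
such that the fiberwise regulator of $\xi_c$, projected to $V_+$, is
$\Phi_c$.
\end{prop}

\begin{proof}
The localization sequence gives $U$ and a class $\xi$ on $\Y_U$ whose
boundary, on the generic fibers over divisors and modulo $H$, is
$\sum c_{m,\gamma}z(m,\gamma)$. We may assume that $U$ avoids all divisors
occurring in this sum and, by averaging, that $\xi$ is invariant. Its
projected regulator $\rho$ is a $\Gamma_L$-invariant section of $V_+$ outside
an analytic subset of $\BD$.

The class $\xi$ is a real combination of rational classes. Each of these has
a normal function $\nu$, a section of
$(V\otimes\CO_\BD)/(\CO_\BD\Omega+2\pi iV)$, and its regulator is
$(\mathrm{Re}\,\nu)_+$. The normal function is horizontal, which means that
$(\nabla\nu,\Omega)=0$. It is also admissible, being of geometric origin
\cite{Sa}.

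\medskip

(I) \emph{We have $D'D''\rho=0$.} By linearity we may take a single $\nu$.
Choose the smooth local lift of $\nu$ whose component in $V_-\otimes\BC$ is
purely imaginary, so that $2\rho=\nu+\bar\nu$. Since $\nu$ is holomorphic
modulo $\Omega$ and horizontal, $\nabla\nu$ has only the bidegrees $(1,0)$
and $(2,-1)$. But $\nabla\rho$ has only the bidegrees $(1,0)$ and $(0,1)$.
Hence $\nabla\nu=2D'\rho$, and $\nabla^2=0$ gives $D''D'\rho=0$.

\medskip

(II) \emph{Singularities.} Near a smooth point of an omitted divisor
$\{t=0\}\subset\BD$, admissibility says that $\nu-\lambda\log t$ extends
holomorphically, where $2\pi i\lambda$ is the monodromy. By horizontality,
$\lambda$ is a Hodge class along the divisor. So $\rho$ has the form
$\lambda_+\log|t|$ plus a smooth section.

If the divisor lies over $S$, then $\lambda$ is the class of the boundary of
$\xi$ up to a universal sign, because cycle classes commute with
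localization. After multiplying $\xi$ by a universal constant,
$\rho_0=\rho-\Phi_c$ is thus smooth there. On the divisor of a root,
$\rho_0$ has a singularity of the same form, with $\lambda$ a multiple of the
root. The reflection in the root belongs to $\Gamma_L$, fixes the divisor and
reverses $\lambda$, so $\lambda=0$. Hence $\rho_0$ is smooth on the
complement $\BD'$ of an analytic subset of codimension at least two. By (I)
and Lemma~\ref{LEMPDE}, $D'D''\rho_0=0$.

\medskip

(III) \emph{We have $\rho_0=0$.} The real form $i(D'-D'')\rho_0$ is closed,
and $\BD'$ is simply connected. So this form is $\nabla s$ for some
$s:\BD'\to V_\BR$. A lattice in a simple Lie group of real rank at least two
has no first cohomology in finite dimensional real representations
\cite[Ch.~IX]{Mar}. Thus $H^1(\Gamma_L,V_\BR)=0$, and we can make $s$
equivariant by adding a constant.

Put $\mu=s+i\rho_0$. Then $\nabla\mu=2iD'\rho_0$ takes values in
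$\Omega^\perp$. For $\Omega$ holomorphic we get
$d(\mu,\Omega)=(\mu,d\Omega)$, so $(\mu,\Omega)$ is holomorphic. By Hartogs'
theorem and the Koecher principle it is a modular form of weight $-1$ for
$\Gamma_L$, and so it vanishes. Therefore $\mu$ is orthogonal to $\Omega$ and
its first derivatives. This forces $\mu\in\BC\Omega$, and
$\rho_0=(\mathrm{Im}\,\mu)_+=0$.
\end{proof}

\begin{cor}\label{CORSP}
Let $(Y,H)$ be a primitively polarized $K3$ surface of degree $2d$ over
$\Qbar$, and let $c\in\N$. There is a class $\xi\in\CH^2(Y,1)\otimes\BR$ such
that
\[
(\reg(\xi_\iota),\omega)=(\Phi_c(x),\omega)
\]
for every $\iota:\Qbar\to\BC$ and $\omega\in T_x^+$, where $x$ is a period
point of $(Y_\iota,H)$.
\end{cor}

\begin{proof}
Take a smooth curve over $\Qbar$ mapping to $S$ and meeting $U$, with a point
whose fiber is $Y$. Let $t$ be a local parameter at that point. By linearity
it suffices to specialize one cycle $\sum(f_j,C_j)$ on the generic fiber,
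with $C_j$ smooth. After a finite base change, the $C_j$ extend to regular
semistable families mapping to $\Y$. We can arrange that the zeros and poles
of $f_j$ are sections through the smooth locus.

On a component $C$ of a special fiber, take the restriction $f_C$ of
$f_j/t^{\mathrm{ord}_Cf_j}$. At a node $xy=t$ where $f_j$ is $x^ay^b$ times a
unit, the two functions $f_C$ have orders $a-b$ and $b-a$. So $\sum(f_C,C)$
pushes forward to a class in $\CH^2(Y,1)$.

Fix $\iota$, and extend a representative of $\omega$ to a smooth family of
closed real $(1,1)$-forms $\omega_t$. Cut each annulus $xy=t$ along
$|x|=|y|$. On either half, $\omega_t$ differs from its value on the
corresponding branch by a form of total mass $O(|t|^{1/2})$. Hence
\[
\sum_j\int_{C_{j,t}}\omega_t\log|f_j|
=\sum_C\int_C\omega\log|f_C|
+\log|t|\sum_C\mathrm{ord}_C(f_j)\int_C\omega+o(1).
\]
The coefficient of $\log|t|$ vanishes because $\omega$ is transcendental. On
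the other hand $(\Phi_c(x_t),\omega_t)$ tends to $(\Phi_c(x),\omega)$, since
the omitted terms of \eqref{EGREEN} are $O(|t\log|t||)$.
\end{proof}

\section{Linear relations among Green functions}\label{SEC6}

\subsection{A Diophantine estimate}

Call $x\in\BD$ \emph{Diophantine} if there is a constant $C$ such that
\[
R(\lambda)\ge\exp\big(-(2+|\lambda|)^C\big)
\quad\text{for all $\lambda\in L^\vee$ with $R(\lambda)\ne0$.}
\]

\begin{lem}\label{LEMDIO}
A period point of a polarized $K3$ surface defined over $\Qbar$ is
Diophantine.
\end{lem}

\begin{proof}
We may assume that $\lambda\in L$ and that $R(\lambda)$ is small, so that
$Q(\lambda)\ge1$. The reflection in $\lambda$ takes $x$ to a point $x'\ne x$
of $\BD$ at distance $O(|\lambda|R(\lambda)^{1/2})$.

The Kuga--Satake construction gives a holomorphic immersion $y\mapsto A_y$ of
$\BD$ into a fine moduli space of principally polarized Abelian varieties
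with level structure. Here $A_y$ is the quotient of the even Clifford algebra
of $V_\BR$ by a fixed rational lattice. The variety $A_x$ is defined over a
number field \cite{An}. Left multiplication by $\lambda$, followed by right
multiplication by a fixed sufficiently divisible non-isotropic vector, is an
isogeny $A_x\to A_{x'}$ of degree polynomial in $|\lambda|$.

So the moduli point of $A_{x'}$ is algebraic, of degree at most polynomial in
$|\lambda|$. An isogeny raises the Faltings height by at most half the
logarithm of its degree. The Weil height of a moduli point is bounded by a
linear function of the Faltings height \cite{Fa}. Thus the point $A_{x'}$ has
Weil height $O(\log(2+|\lambda|))$. By Liouville's inequality its distance
from $A_x$ is at least $\exp(-(2+|\lambda|)^{C'})$.
\end{proof}

For the rest of this section, fix finitely many Diophantine points $x_i$ and
vectors $\omega_i\in T_{x_i}^+$, for $i\in I$. We write $R_i$ and $T_i$ for
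the objects attached to $x_i$.

\begin{lem}\label{LEMSCALE}
Let $h(N)$ be the maximum of $-\log R_i(\lambda)$ over $i\in I$ and
$\lambda\in L^\vee$ with $|\lambda|\le N$ and $R_i(\lambda)\ne0$. Then
$h(N)\le N^{1/8}$ for arbitrarily large $N$.
\end{lem}

\begin{proof}
Otherwise $N^{1/8}<h(N)\le N^C$ for some $C\ge1$ and all large $N$. Put
$N_k=N^{(16C)^k}$ for $1\le k\le21|I|+1$, and let $(i_k,\lambda_k)$ attain
$h(N_k)$. Some $22$ of these pairs have the same index $i$. Since
$\dim V=21$, their vectors satisfy a nontrivial integral relation with
coefficients $N^{O(1)}$. Project it to $V_-$ at $x_i$. If $k$ is the first
index that occurs, we get
\[
\exp(-N_k^C/2)\le N^{O(1)}\exp(-N_k^{2C}/2),
\]
which is false for large $N$.
\end{proof}

\subsection{From Green functions to theta series}

\begin{prop}\label{PROPGT}
Suppose that $\sum_i(\Phi_{m,\gamma}(x_i),\omega_i)=0$ for all $m>0$ and all
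$\gamma$. Then for all $\gamma$, $m$ and $\rho$,
\begin{equation}\label{EVAN}
\sum_i\ \sum_{\lambda\in\gamma,\ Q(\lambda)=m,\ R_i(\lambda)=\rho}
(\lambda,\omega_i)=0 .
\end{equation}
\end{prop}

\begin{proof}
Terms with $R_i(\lambda)=0$ have $(\lambda,\omega_i)=0$, and are omitted
throughout. For $\mathrm{Im}\,\tau=v>0$ and $\mathrm{Im}\,z=-y<0$ put
\[
G_\gamma(\tau,z)=\sum_i\sum_{\lambda\in\gamma}(\lambda,\omega_i)\,
E_1\big(-2\pi\sqrt{-1}\,(\tau-z)R_i(\lambda)\big)\,q^{Q(\lambda)}.
\]
Since $E_1(s)\le e^{-s}\log(1+1/s)$ for $s>0$, each term is at most a
constant times
\begin{equation}\label{ETERM}
|\lambda_+|\,e^{-2\pi vQ(\lambda_+)-2\pi yR_i(\lambda)}
\log\Big(1+\frac1{(v+y)R_i(\lambda)}\Big).
\end{equation}
As the $x_i$ are Diophantine, the series converges to a holomorphic function.
By the hypothesis and \eqref{EGREEN},
$G(\tau,\bar\tau)=\sum_i(\Psi(\tau,x_i),\omega_i)$. By the identity theorem,
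$G$ is therefore modular of weight $(\kappa,0)$ for the diagonal action on
$(\tau,z)$.

Fix $v>0$. By Lemma~\ref{LEMSCALE}, we can let $N\to\infty$ through values
with $h(N^2)\le N^{1/4}$. Put $y=\exp(-2N^{1/4})$.

\medskip

(I) \emph{$G(\alpha+iv,\alpha-iy)$ tends to zero, uniformly over rational
numbers $\alpha$ of denominator $b\le N$.} An element of
$\mathrm{SL}_2(\BZ)$ taking $\alpha$ to $\infty$ replaces $v,y$ by
$v'=1/(b^2v)$ and $y'=1/(b^2y)$, at the cost of the bounded factor
$(bv)^{-\kappa}$. Apply \eqref{ETERM} at the new point. If
$|\lambda|\le N^2$, then $y'R_i(\lambda)\ge N^{-2}\exp(N^{1/4})$, and there
are only $N^{O(1)}$ such terms. If $|\lambda|>N^2$, then
\[
v'Q(\lambda_+)+y'R_i(\lambda)\gg|\lambda|^2/N^2\ge|\lambda|,
\]
while the logarithm in \eqref{ETERM} is $O(|\lambda|^C)$. Both parts of the
sum tend to zero.

\medskip

(II) Fix $\gamma$ and $m\in Q(\gamma)+\BZ$. For a prime $p\le N$, average
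$\e(-m\alpha)G_\gamma(\alpha+iv,\alpha-iy)$ over $\alpha=a/p$, $0\le a<p$. By
(I),
\[
\sum_i\ \sum_{\lambda\in\gamma,\ p\,\mid\,Q(\lambda)-m}(\lambda,\omega_i)\,
E_1\big(2\pi(v+y)R_i(\lambda)\big)\,e^{-2\pi vQ(\lambda)}=o(1).
\]
Now average over the primes $p\le N$. A term with $Q(\lambda)\ne m$ occurs
for only $O(\log(2+|\lambda|))$ primes. Multiply \eqref{ETERM} by this weight
and sum over $\lambda$. The terms with $R_i(\lambda)\le1$ give $O(1)$, by the
Diophantine bound. Comparing the other terms with an integral over $V_\BR$,
we bound them by a constant times
\[
\int_1^\infty e^{-y\rho}\log(2+\rho)\,\frac{d\rho}{\rho}
\ll\log^2(1/y)\ll N^{1/2}.
\]
There are $\gg N/\log N$ primes, so the terms with $Q(\lambda)\ne m$
disappear in the limit. What remains is
\[
\sum_i\sum_{\lambda\in\gamma,\ Q(\lambda)=m}(\lambda,\omega_i)\,
E_1(2\pi vR_i(\lambda))=0\qquad\text{for all }v>0 .
\]
Differentiating in $v$ gives a vanishing Dirichlet series whose coefficients
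are the sums \eqref{EVAN}.
\end{proof}

\subsection{Separation of lattice vectors}

Unrelated vectors may have equal values of $Q$ and $R$. The next result shows
that such coincidences cannot account for \eqref{EVAN}.

\begin{prop}\label{PROPRAT}
Assume \eqref{EVAN}, and that the $T_i$ have the same dimension and no
complex multiplication. Fix $i$ and $\gamma$. For all $\lambda\in T_i$
outside a finite union of proper subspaces,
\[
\sum_{i'\in I}\ \sum_{g:\ g\lambda\in\gamma}(g\lambda,\omega_{i'})=0,
\]
where $g$ runs over the Hodge and anti-Hodge isometries $T_i\to T_{i'}$.
\end{prop}

\begin{proof}
Let $P_i$ be the orthogonal projector onto $V_-$ at $x_i$, and put $P=(P_i)$.
Let $J$ be the smallest $\BQ$-space of $I$-tuples of self-adjoint
endomorphisms of $V$ that is closed under squaring and has $P\in J_\BR$. It
is a Jordan algebra, so it contains $jk+kj$ and $jkl+lkj$ along with $j,k,l$.
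The isometries $g$ in the statement are exactly those that intertwine the
projectors. By minimality, the $i$-th component of any $j\in J$ has image in
$T_i$, and every $g$ intertwines $j$.

Call two pairs $(i,\lambda)$ and $(i',\lambda')$ in $I\times V$
\emph{equivalent} if $Q(\lambda)=Q(\lambda')$ and
$(j_i\lambda,\lambda)=(j_{i'}\lambda',\lambda')$ for all $j\in J$.

\medskip

(I) \emph{The sum of $(\lambda,\omega_i)$ over the pairs with
$\lambda\in\gamma$ in any equivalence class is zero.} Let
$\mathbf G=\mathrm{Mp}(V_\BR\otimes\BR^2)^I$. Each factor acts on Schwartz
functions on $V_\BR$ by the Weil representation. Put
\[
f_i(\lambda)=(\lambda,\omega_i)e^{-2\pi(Q(\lambda)+2R_i(\lambda))},\qquad
\vartheta(h)=\sum_i\sum_{\lambda\in\gamma}(h_if_i)(\lambda)
\quad(h\in\mathbf G).
\]
The function $\vartheta$ is continuous, and left invariant under an
arithmetic lattice $\mathbf\Gamma$. Let $\mathbf H$ be the connected subgroup
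with Lie algebra $P\otimes\mathfrak{sl}_2\oplus(1-P)\otimes\mathfrak{sl}_2$.
The $f_i$ are eigenvectors for its two rotation subgroups, with characters
independent of $i$. By the Iwasawa decomposition, each value of $\vartheta$
on $\mathbf H$ is a multiple of a sum
\[
\sum_i\sum_{\lambda\in\gamma}(\lambda,\omega_i)\,
\e\big(\tau Q(\lambda)+(\tau-z)R_i(\lambda)\big),\qquad\tau,\bar z\in\BH .
\]
These sums vanish by \eqref{EVAN}.

The group $\mathbf H$ is generated by unipotent one-parameter subgroups. By
Ratner's theorem \cite{Ra}, the closure of $\mathbf\Gamma\mathbf H$ is
$\mathbf\Gamma\mathbf M$ for a connected subgroup
$\mathbf M\supset\mathbf H$. Its Lie algebra $\mathfrak m$ is defined over
$\BQ$ \cite[Prop.~3.2]{Sh}. Thus $\vartheta$ vanishes on $\mathbf M$.

Let $\mathsf e,\mathsf f,\mathsf h$ be the standard basis of
$\mathfrak{sl}_2$. The self-adjoint $j$ with
$j\otimes\mathsf e\in\mathfrak m$ form a space defined over $\BQ$ which
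contains $1$ and $P$. It is closed under squaring, because
\[
[[j\otimes\mathsf e,1\otimes\mathsf f],j\otimes\mathsf e]
=2j^2\otimes\mathsf e .
\]
So it contains $J$. Evaluating $\vartheta$ at $\exp(j\otimes\mathsf e)$ gives
\[
\sum_i\sum_{\lambda\in\gamma}f_i(\lambda)\,
\e\big((j_i\lambda,\lambda)/2\big)=0\qquad(j\in J_\BR+\BR\cdot1).
\]
This is an absolutely convergent sum of characters of a vector group, so the
coefficient of each character is zero. The exponential factor in $f_i$ is
constant on an equivalence class, which proves (I).

\medskip

From now on fix $i$, write $T=T_i$ and $x_i=\BC\Omega$, and drop the
subscripts from $j$.

\medskip

(II) \emph{There is $j\in J$ with $(j\Omega,\Omega)\ne0$.} Suppose not. Then
$W=J_\BC\Omega$ is a totally isotropic space containing $\Omega$. For
$j,k\in J_\BC$, the vector $Pjk\Omega$ lies in $V_-\otimes\BC$ and is
orthogonal to $\Omega$, so it is a multiple of $\Omega$. Since
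$kjP+Pjk\in J_\BC$, it follows that $kj\Omega\in W$. Thus $W$ is stable under
$J$.

Every $J$-stable subspace of $T$ is nondegenerate, since its real span is
stable under $P$. So $T$ is a semisimple module over the associative algebra
generated by $J$, and so is $T_\BC$. Choose a projector $\varpi$ of $T_\BC$
onto $W$ that commutes with $J$. It commutes with $P$, so
$\varpi\overline\Omega\in W\cap(V_-\otimes\BC)=\BC\Omega$. Hence
$(\varpi\Omega,\overline\Omega)\ne0=(\Omega,\varpi\overline\Omega)$, and
$\varpi$ is not self-adjoint.

The commutant of $J$ is defined over $\BQ$ and closed under adjoints. It
therefore contains a nonzero skew-adjoint rational endomorphism of $T$. This
endomorphism commutes with $P$ and is skew on the plane $V_-$, so it is a
Hodge endomorphism. That contradicts the absence of complex multiplication.

\medskip

(III) \emph{We have $J\lambda=T$ for $\lambda\in T$ outside two proper
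subspaces.} For $j$ as in (II), $PjP$ has two distinct eigenvalues on $V_-$.
The projectors onto its eigenlines are real combinations of $P$ and $PjP$. If
$\lambda$ is orthogonal to neither line, then $J_\BR\lambda\supset V_-$, and
so $J\lambda=T$.

\medskip

(IV) \emph{For such $\lambda$, the class of $(i,\lambda)$ consists of the
pairs $(i',g\lambda)$.} These pairs lie in the class, since $g$ intertwines
$J$. Conversely, let $(i',\lambda')$ lie in it. Then
$(j\lambda,k\lambda)=(j\lambda',k\lambda')$ for $j,k\in J$. This bilinear
form on $J$ has rank $\dim T=\dim T_{i'}$, so $g(j\lambda)=j\lambda'$ defines
an isometry $T\to T_{i'}$.

Since $kjk\in J$, we have $(j\mu,\mu)=(jg\mu,g\mu)$ for every
$\mu=k\lambda\in T$. So $g$ intertwines $J$, and hence $P$. It follows that
$P(\lambda'-g\lambda)=0$, so $\lambda'-g\lambda$ lies in the positive
definite space $T_{i'}^\perp$. As $Q(\lambda')=Q(g\lambda)$, we get
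$\lambda'=g\lambda$.

\medskip

There are finitely many $g$. Outside finitely many further subspaces the
pairs $(i',g\lambda)$ are distinct, and the proposition follows from (I).
\end{proof}

\section{Proof of Theorem \ref{THM1}}\label{SEC7}

If $X$ is Abelian, its Kummer surface is defined over $K$ and has a genus one
fibration over $\Qbar$. The natural correspondence identifies the spaces $T$
and doubles the form, so it preserves (a), (b) and (c2). The algebraic part
of the target is always reached by decomposable classes, as we recall below.
We may therefore assume that $X$ is a $K3$ surface.

\subsection{A sequence of isogenous surfaces}

Fix an embedding $\Qbar\subset\BC$. Write $T=T(X_\BC)\subset T_f$ and
$\NS_\BQ=\NS(\overline X)\otimes\BQ$, and put $G_K=\Gal(\Qbar/K)$.

\begin{lem}\label{LEMLAT}
There are an even unimodular lattice $\Lambda_0\subset H(X_\BC)$ of full rank
and a vector $a+\beta\in\Lambda_0$, with $a\in\NS_\BQ$ and $\beta\in T$, such
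that the closure $\delta\subset T_f$ of $\beta+(\Lambda_0\cap T)$ satisfies
\begin{equation}\label{EDISJ}
g\delta\cap-\delta=\emptyset\qquad\text{for all }g\in G_K .
\end{equation}
\end{lem}

\begin{proof}
In case (c1), take $\Lambda_0=H^2(X_\BC,\BZ(1))$, and let $a+\beta$ lift an
element of the discriminant group that is not conjugate to its negative. The
gluing of the two discriminant groups is Galois equivariant, which gives
\eqref{EDISJ}.

In case (c2), let $f$ be the class of a genus one fiber. Choose an isotropic
$e\in\NS_\BQ$ with $(e,f)=1$. Projection identifies the integral lattice
$f^\perp/\BZ f$ with an even unimodular lattice $\Lambda'$ in
$\langle e,f\rangle^\perp$. Let $\widehat T'$ be the closure of
$\Lambda'\cap T$ in $T_f$.

Since $T_f$ is asymmetric and $G_K$ is compact, some nonempty open subset of
$T_f$ has the property \eqref{EDISJ}. After rescaling, we may take this
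subset to be $\beta+\widehat T'$ with $\beta\in T$. Let $\Lambda_0$ be the
image of $\BZ e\oplus\BZ f\oplus\Lambda'$ under the isometry
\[
e\mapsto e+\beta-Q(\beta)f,\qquad f\mapsto f,\qquad
y\mapsto y-(y,\beta)f\quad(y\in\Lambda').
\]
Then $\Lambda_0\cap T\subset\Lambda'\cap T$, and the image of $e$ is the
required vector.
\end{proof}

We may add any element of $\Lambda_0\cap\NS_\BQ$ to $a$. So we can assume
that $a\cdot a>0$ and that $a$ is orthogonal to no root of this lattice.
Write $a=tH$ with $H\in\Lambda_0$ primitive, and put $2d=H\cdot H$.

Choose an odd prime $p$ such that
$\Lambda_0\otimes\BZ_p=H^2(X_\BC,\BZ_p(1))$, and such that this lattice is
the direct sum of its algebraic part and its transcendental part $T_p$. Then
$T_p$ is stable under $G_K$, and $\delta=\delta^p\times T_p$, where the
prime-to-$p$ part $\delta^p$ still satisfies \eqref{EDISJ}.

By (a), $T_p$ has rank at least three. Being unimodular, it has a hyperbolic
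summand $\BZ_pe'\oplus\BZ_pf'$. For $k\ge1$, replace this summand by
$\BZ_pp^{-k}e'\oplus\BZ_pp^kf'$ to get a lattice $T_{p,k}$. Making this
change at $p$, and none elsewhere, turns $\Lambda_0$ into an even unimodular
lattice $\Lambda_k$ with the same algebraic part. The closure of
$\{\lambda\in T:\lambda+tH\in\Lambda_k\}$ is
\[
\delta_k=\delta^p\times T_{p,k}.
\]

By surjectivity of the period map, $(\Lambda_k,H)$ is the cohomology of a
polarized $K3$ surface $(Y_k,H_k)$ of degree $2d$. By Buskin's theorem
\cite{Bu}, the rational Hodge isometry $H(Y_k)\to H(X_\BC)$ is induced by an
algebraic cycle. The conjugates of $Y_k$ under $\mathrm{Aut}(\BC/\Qbar)$ are
then also isogenous to $X_\BC$. By the Torelli theorem there are only
countably many of them, so $Y_k$ is defined over $\Qbar$. The cycle can be
specialized to $\Qbar$ as well. For every $\iota:\Qbar\to\BC$ extending
$\sigma$, we use it to identify $H(Y_{k,\iota})$ with $H(X_\sigma)$.

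\subsection{End of the proof}

Let $(\omega_\sigma)$ be an element of $H^3_\D(X_{/\BR},\BR(2))$ orthogonal
to the image of $\reg$. The pairing on this space is nondegenerate, so it
suffices to prove that all $\omega_\sigma$ vanish. Taking norms, we have
\begin{equation}\label{ENORM}
\sum_{\iota:K'\to\BC}(\reg(\xi_\iota),\omega_{\iota|K})=0
\end{equation}
for every finite extension $K'/K$ and $\xi\in\CH^2(X_{K'},1)$.

For a constant $f\in K'^\times$ on a curve $C$, this reads
$\sum_\iota\log|\iota f|\,(C_\iota,\omega_{\iota|K})=0$. The terms for
$\iota$ and $\bar\iota$ are equal. Weak approximation therefore shows that
every $\omega_\sigma$ is transcendental.

Let $k$ range from $1$ to $\mathrm{codim}\,\N+1$. Take $K'$ to be a Galois
extension of $K$ over which these $(Y_k,H_k)$ and the correspondences are
defined. For $\iota:K'\to\BC$ let $x_{k,\iota}$ be a period point of
$Y_{k,\iota}$, and put
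\[
\varphi_k(c)=\sum_\iota(\Phi_c(x_{k,\iota}),\omega_{\iota|K}).
\]
For $c\in\N$, push the class of Corollary~\ref{CORSP} from $Y_k$ to
$\overline X$, and apply \eqref{ENORM} over a field of definition. This gives
$\varphi_k(c)=0$. So there are real numbers $s_k$, not all zero, such that
$\sum s_k\varphi_k$ vanishes on \emph{all} families $c$.

By Lemma~\ref{LEMDIO}, we may apply Propositions~\ref{PROPGT} and
\ref{PROPRAT} to the points $x_{k,\iota}$, the vectors
$s_k\omega_{\iota|K}$ and the coset $\gamma_t$.

Suppose that $\omega_\sigma\ne0$, and identify $T(X_\sigma)\otimes\BA_f$ with
$T_f$. By (a) and (b), the only Hodge or anti-Hodge isometries from
$T(X_\sigma)$ to a space $T(X_{\sigma'})$ are $\pm1$ and $\pm F_\infty$. As
$\iota$ runs over the extensions of $\sigma$, the coset $\gamma_t$ of
$Y_{k,\iota}$ cuts out the sets $T(X_\sigma)\cap g\delta_k$, for
$g\in\Gal(K'/K)$. The map $F_\infty$ takes the set for $\iota$ to the set for
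$\bar\iota$, and $\omega_\sigma$ to $\omega_{\bar\sigma}$. So the terms
$\pm F_\infty$ repeat the terms $\pm1$, and Proposition~\ref{PROPRAT} gives
\[
(\lambda,\omega_\sigma)\sum_ks_k\sum_g
\big(\mathbf 1_{g\delta_k}(\lambda)-\mathbf 1_{g\delta_k}(-\lambda)\big)=0
\]
for $\lambda\in T(X_\sigma)$ outside finitely many proper subspaces. The
double sum is a locally constant function on $T_f$ which vanishes on a dense
subset. It therefore vanishes identically.

Let $l$ be the largest index with $s_l\ne0$, and take $\lambda\in\delta_l$
with $p$-component $p^{-l}e'$. By \eqref{EDISJ} for $\delta^p$, the vector
$-\lambda$ lies in no $g\delta_k$. For $k<l$ we have
$gT_{p,k}\subset p^{-k}T_p$, so $\lambda\notin g\delta_k$. The double sum at
$\lambda$ is thus a positive multiple of $s_l$. This contradiction proves the
theorem. \qed

\section{Proof of Corollary \ref{COR1}}\label{SEC8}

In (i) and (ii) the space $T$ has odd dimension, so (a) holds. If
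$\NS(\overline X)$ is generated by a class of square $2d>2$, its discriminant
group is $\BZ/2d$ with trivial Galois action, and is asymmetric. This proves
(i). The same group is the discriminant group of the transcendental lattice,
so $T_f$ is asymmetric too. This proves the first case of (ii).

Let $X$ be the Jacobian of $y^2=f(x)$ as in (ii). The $2$-adic part of $T_f$
is the space of self-adjoint endomorphisms of trace zero of the rational Tate
module, with Galois acting by conjugation. Split the integral Tate module
into two orthogonal unimodular planes, and let $\lambda$ act on them by $1$
and $-1$. An element taking $\lambda$ to $-\lambda$ interchanges the planes.
Modulo $2$, the splitting corresponds to a partition of the six Weierstrass
points into two triples. No Galois element interchanges the triples, since
the point at infinity is rational. So $T_f$ is asymmetric.

In (iii), $T$ is the space of endomorphisms of trace zero of
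$H_1(E_\sigma,\BQ)$, which has dimension three. Up to sign, an isometry
between two such spaces is conjugation by an isomorphism of the groups $H_1$.
A Hodge isometry therefore comes from an isogeny of the curves. This gives
(a) and (b).

Let $F=\BQ(\sqrt{-D})\subset K$, and take $\lambda\in T$ with $\lambda^2=-D$.
If $g\in G_K$ takes $\lambda$ to $-\lambda$, then $g$ is semilinear over
$F\otimes\BA_f$. So $\det g$ is minus a norm from $(F\otimes\BA_f)^\times$,
and the quadratic character of $F$ takes the value $-1$ on it. But $\det g$
is the cyclotomic character of $g$. Hence $g$ acts nontrivially on $F$, which
is absurd. So $T_f$ is asymmetric. \qed

\section{Proof of Theorem \ref{THM2}}\label{SEC9}

(i) We first show that the vectors $\Phi_c(x)$, $c\in\N$, span $V_+$ at some
$x$ with $T_x=V$. Suppose not. Almost every point of $\BD$ is Diophantine, by
the Borel--Cantelli lemma. So we can choose $\mathrm{codim}\,\N+1$
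Diophantine points $x_i$ with $T_i=V$, such that the only Hodge or anti-Hodge
isometries among the $T_i$ are the maps $\pm1:T_i\to T_i$.

At each $x_i$ choose $\omega_i\ne0$ in $V_+$ orthogonal to all $\Phi_c(x_i)$,
$c\in\N$. Some nontrivial combination $\sum s_i(\Phi_c(x_i),\omega_i)$ then
vanishes for all families $c$. Since $d\ge2$, there is a coset
$\gamma\ne-\gamma$. Propositions~\ref{PROPGT} and \ref{PROPRAT} give
$s_i(\lambda,\omega_i)=0$ for all $\lambda\in\gamma$ outside finitely many
proper subspaces. Hence every $s_i$ is zero, a contradiction.

Thus there are $19$ classes $\xi_c$, defined over a common open set $U$,
whose regulators are independent at one point. Regulators vary real
analytically, so they are independent at a general point. If $X$ is defined
over $k$, the fiber of $S\to\F$ over it is the spectrum of a finite \'etale
$k$-algebra. Restrict $\xi_c$ to this fiber and take the norm to $k$. As
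$\xi_c$ is invariant, this only multiplies its regulator by the degree of
$S\to\F$. The line of the polarization is supplied by a decomposable class.

\medskip

(ii) Write the surface as a double plane $Y:w^2=f(x,y,z)$ over a finitely
generated field $k_0\subset\BC$. Choose $t\in\BC$ transcendental over $k_0$,
and take the model $tw^2=f(x,y,z)$ over $k_0(t)$. A class on this model
spreads out to a family $\xi_s\in\CH^2(Y_\BC,1)$, parametrized by an open
subset of the line with coordinate $s=\sqrt t$. The covering involution of
$Y$ takes $\xi_s$ to $\xi_{-s}$.

By Beilinson's rigidity theorem (see \cite{MS}), the transcendental part of
$\reg(\xi_s)$ does not depend on $s$. The involution acts on $T(Y_\BC)$ by
$-1$, so this part is zero. \qed

\end{document}
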